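# Optimal rates and Gaussian fluctuations for fully nonlinear elliptic difference equations in i.i.d. environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study smooth, uniformly elliptic, fully nonlinear difference equations with i.i.d. coefficients on $\mathbb Z^d$, $d\ge2$, without assuming convexity. We prove that the effective operator is smooth and that the optimal convergence exponent is $\min(d/2,2)$. We also prove a central limit theorem for the solution in every dimension. For $d=2,3$, the whole rescaled error converges in law, in the uniform norm, to a Gaussian field. The limit theorems are new even for linear equations, that is, for random walks in a balanced random environment.

## 1. Introduction

### 1.1 Setting and results

Let $\mathcal E\subset\mathbb Z^d\setminus\{0\}$ be a finite set containing the standard basis. For lattice functions and smooth functions respectively, put
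$$\nabla^2u(x)=\big(u(x+e)+u(x-e)-2u(x)\big)_{e\in\mathcal E},\qquad \partial^2u=(e\cdot D^2u\,e)_{e\in\mathcal E}.$$
Let $(F_x)_{x\in\mathbb Z^d}$ be i.i.d. random smooth functions $\mathbb R^{\mathcal E}\to\mathbb R$ such that, for deterministic constants,
$$0<\lambda\le \partial F_x/\partial p_e\le\Lambda,\qquad |F_x(0)|\le K_0,\qquad \sup|D^kF_x|\le K_k\quad(k\ge2).$$
The linear case $F_x(p)=a(x)\cdot p$ is the balanced random walk of [La, GT1]. Nonlinear examples include the entropy-regularized Bellman operators $\log\sum_j\exp(a^j(x)\cdot p+c^j(x))$ and their nonconvex min–max analogues.

Set $\beta=\min(d/2,2)$, and write $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$. For $r\ge1$, let $H_{r,p}=r^{-2}u$, where $u$ is the bounded solution of the cell problem
$$r^{-2}u=F_x(p+\nabla^2u)\quad\text{on }\mathbb Z^d.$$

**Theorem 1.** There is a deterministic $\bar F\in C^\infty(\mathbb R^{\mathcal E})$, with $\lambda\le\partial\bar F/\partial p_e\le\Lambda$, such that for all $k\ge0$, $q<\infty$ and $\eta>0$, locally uniformly in $p$,
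$$\big\|D_p^k\big(H_{r,p}(0)-\bar F(p)\big)\big\|_q\le Cr^{-\beta+\eta}.$$

Let $D$ be a smooth bounded domain, and let $\bar u\in C^\infty(\bar D)$ solve $\bar F(\partial^2\bar u)=f$. If the $F_x$ are all convex or all concave, so is $\bar F$, and all smooth Dirichlet data then give such a $\bar u$ by Evans–Krylov and Schauder theory [GiT, Ch. 17]. In general, smoothness of $\bar u$ is an assumption.

Extend $\bar u$ to a function in $C_c^\infty(\mathbb R^d)$. Put $D_\ell=\ell D\cap\mathbb Z^d$ and $\bar U=\ell^2\bar u(\cdot/\ell)$. Let $U$ solve
$$F_x(\nabla^2U(x))=f(x/\ell)\ \text{ in }D_\ell,\qquad U=\bar U\ \text{ outside }D_\ell. \tag{1.1}$$
Define $u_\ell(x/\ell)=\ell^{-2}U(x)$. Lattice functions are interpolated multilinearly when needed.

**Theorem 2.** For all $q<\infty$ and $\eta>0$,
$$\big\|\sup\nolimits_D|u_\ell-\bar u|\big\|_q\le C\ell^{-\beta+\eta}.$$

Let $\bar G$ be the Dirichlet Green function of $-D\bar F(\partial^2\bar u)\cdot\partial^2$ in $D$, and let $\mathcal W$ be white noise.

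**Theorem 3.** There is a continuous $Q:\mathbb R^{\mathcal E}\to[0,\infty)$, with $Q(p)=0$ if and only if $F_0(p)$ is almost surely constant, such that the Gaussian field
$$\mathcal U(x)=\int_D\bar G(x,y)\sqrt{Q(\partial^2\bar u(y))}\,\mathcal W(dy)$$
(a random distribution if $d\ge4$) has the following properties.

(a) For every $d\ge2$ and every Lipschitz $\varphi$,
$$\ell^{-d/2}\sum_{x\in D_\ell}\varphi(x/\ell)\,(u_\ell-\mathbb Eu_\ell)(x/\ell)\ \Longrightarrow\ \int_D\varphi\,\mathcal U .$$

(b) If $d\in\{2,3\}$, then $\ell^{d/2}(u_\ell-\bar u)\Rightarrow\mathcal U$ in $C(\bar D)$, and $\|\sup_D|u_\ell-\bar u|\|_q\le C_q\ell^{-d/2}$ for all $q<\infty$.

(c) If $Q(\partial^2\bar u)\not\equiv0$ in $D$, then $\mathbb P(\sup_D|u_\ell-\bar u|\ge c\ell^{-2})\to1$ for some $c>0$.

By (b) and (c), the exponent $\beta$ is optimal whenever $F_0(\partial^2\bar u(y))$ is truly random for some $y\in D$.

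### 1.2 Previous results

*Nonlinear equations.* Caffarelli, Souganidis and Wang [CSW] proved qualitative homogenization. Caffarelli and Souganidis [CS] obtained a subalgebraic rate. The best rate known to me is that of Armstrong and Smart [AS]: $\ell^{-\alpha}$ for an unspecified small $\alpha>0$, with an effective operator known to be Lipschitz. These papers treat Lipschitz operators in the continuum.

*Linear equations.* Armstrong and Lin [AL] proved optimal bounds for the cell problem. On the lattice, building on [GPT], Guo and Tran [GT1] proved Green function and invariant measure bounds and optimal semigroup decay. In [GT2] they obtained the Dirichlet rates $\ell^{-1}$ for $d\ge3$ and $\ell^{-1}(\log\ell)^{2+\eta}$ for $d=2$, and asked for the optimal rate when $d=2$. With boundary data as in (1.1), Guo, Sprekeler and Tran [GST] reached $\ell^{-3/2}$ for $d=3$ and $\ell^{-2}\log\ell$ for $d\ge4$. For recent continuum results see [AFL, HM].

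*What is new.* To my knowledge, Theorems 1 and 2 give the first optimal exponent, and the first proof of smoothness of $\bar F$, for a general class of random fully nonlinear equations. Theorem 3 is new also in the linear case. For smooth data it answers the question of [GT2]: the rate for $d=2$ is exactly $\ell^{-1}$.

We do not treat continuum equations or nonsmooth $F_x$. For linear equations with $d\ge3$, the upper bounds of [GST] are finer than Theorem 2.

### 1.3 Method

As in [AL, GT1], we combine concentration with Green function bounds. The difficulty is that the relevant Green function belongs to a linearization of the equation, whose coefficients depend nonlocally on the environment. Section 4 overcomes this by showing that the lattice Hessian of any almost quadratic solution is close to a canonical stationary field. The argument combines ideas of Savin [S] and Avellaneda–Lin [AvL]. Section 5 replaces higher-order correctors by an interpolation bootstrap. It uses reflection symmetry, whose relevance was observed in [GST].

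In divergence form, homogenization of linearized equations was developed in [AFK, FN], and fluctuations were studied in [BSW, GM, DGO]. Our martingale decomposition follows [BSW].

### 1.4 Notation

Constant vectors $p$ range over a fixed bounded set, and estimates are uniform on it. Constants may depend on this set, the law of $F_0$, $D$ and $\bar u$. The letter $\sigma$ denotes a positive exponent, independent of $q$ and $\eta$, that may decrease from line to line.

We write $\langle x\rangle=1+|x|$, $B_r(z)$ for a lattice ball, $\bar S=S\cup(S\pm\mathcal E)$ for $S\subset\mathbb Z^d$, and $\operatorname{av}_S$ for the average over $S$.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\ell^{-N})$ for every $N$. We say so when the large parameter is not $\ell$. In union bounds, radii are rounded to integers, which only changes constants.

For deterministic $Y>0$, we write $X\prec Y$ if $\|X\|_q\le C_{q,\eta}\ell^\eta Y$ for all $q<\infty$ and $\eta>0$. This relation is stable under products, conditional expectations, and maxima over polynomially many indices. Given a crude bound $X\prec\ell^CY$, which is always available below, it is equivalent to "$|X|\le\ell^\eta Y$ w.o.p. for every $\eta>0$".

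Let $X^z$ be $X$ computed with $F_z$ replaced by an independent copy $F_z'$, and put $\Delta_zX=X^z-X$. The Burkholder and Minkowski inequalities give
$$\|X-\mathbb EX\|_q^2\le C_q\sum_z\|\Delta_zX\|_q^2\qquad(q\ge2). \tag{1.2}$$

## 2. Deterministic estimates

A *coefficient field* is a map $a:\mathbb Z^d\to[\lambda,\Lambda]^{\mathcal E}$. The *linearization between* two fields $P,P'$ is the coefficient field
$$b(x)=\int_0^1DF_x\big(tP(x)+(1-t)P'(x)\big)\,dt .$$
It satisfies $F_x(P)-F_x(P')=b\cdot(P-P')$. Our equations therefore obey the comparison principle, and Perron's method gives unique solutions.

We use three estimates of Kuo and Trudinger [KT], valid for every coefficient field.

* **ABP.** If $a\cdot\nabla^2w\ge-|g|$ on $S\subset B_R$, then $\max_Sw\le\max_{\bar S\setminus S}w+CR(\sum_S|g|^d)^{1/d}$.
* **Hölder estimate.** There is $\vartheta\in(0,1)$ such that, for $x,y\in B_R$,
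$$|w(x)-w(y)|\le C(|x-y|/R)^\vartheta\big(\max\nolimits_{\bar B_{2R}}|w|+R^2\max\nolimits_{B_{2R}}|a\cdot\nabla^2w|\big).$$
* **Local maximum principle.** If $w\ge0$ and $a\cdot\nabla^2w\ge0$ on $B_{2R}$, then $\max_{B_R}w\le C(\operatorname{av}_{\bar B_{2R}}w^d)^{1/d}$.

Let $G_r^a=(r^{-2}-a\cdot\nabla^2)^{-1}$. Then $\pi_r^a=r^{-2}G_r^a$ is a Markov kernel, and
$$\pi_R=\tfrac{r^2}{R^2}\pi_r+\big(1-\tfrac{r^2}{R^2}\big)\pi_R\pi_r\qquad(r\le R). \tag{2.1}$$
Let $[g]_{x,r}$ be the $L^d$ norm of $g$ for the probability weight on $\mathbb Z^d$ proportional to $\exp(-c|\cdot-x|/r)$, where $c>0$ is small and fixed.

Parts (c) and (d) below are lattice versions of estimates of Fabes–Stroock [FS] and F.-H. Lin [Li].

**Lemma 4.** Let $r\ge1$. There are $m,\nu>0$ such that:

(a) $\sum_y\pi_r(x,y)\exp(c|x-y|/r)\le C$. If $r^{-2}w=a\cdot\nabla^2w$ on $B_{kr}(x)$, then $|w(x)|\le C\exp(-ck)\max_{\bar B_{kr}(x)}|w|$.

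(b) $|\pi_rg(x)|\le C[g]_{x,r}$.

(c) $\pi_r(x,B_{2s}(z))\le C\pi_r(x,B_s(z))$ for all $x,z$ and $1\le s\le r$. Also $\pi_r(x,E)\ge c(|E|/r^d)^m$ for $E\subset B_r(x)$.

(d) If $r\ge C$ and $r^{-2}|w|+|a\cdot\nabla^2w|\le t$ on $B_{3r}$, then $\operatorname{av}_{B_r}(|\nabla^2w|\wedge1)\le Ct^\nu$.

*Proof.* (a) Use the barrier $\Psi(y)=\sum_i\cosh(c(y_i-x_i)/r)$, which satisfies $a\cdot\nabla^2\Psi\le\frac12r^{-2}\Psi$.

(b) Suppose first that $g\ge0$ is supported in $B_r(z)$, and let $M=\sup\pi_rg$. ABP and (a), on balls of radius $kr$, give
$$M\le Ckr^{-1}\big(\textstyle\sum g^d\big)^{1/d}+C\exp(-ck)M.$$
Fix $k$ large to absorb the last term. By (a), $\pi_rg(x)\le CM\exp(-c|x-z|/r)$. For general $g$, sum over a covering and use Hölder's inequality.

(c) Put $\mu=\pi_r(x,\cdot)$. We claim that there is $\delta>0$ such that, for every lattice cube $I$ of side $s\le8r$,
$$E\subset I,\quad |E|\ge(1-\delta)|I|\quad\Longrightarrow\quad\mu(E)\ge c\mu(3I). \tag{2.2}$$
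For bounded $s$ this holds because the adjoint equation for $\mu$ gives $\mu(y)\ge c\mu(y')$ for nearest neighbours.

For large $s$, let $\phi=\exp(-K|\cdot-x_I|^2/s^2)$, where $x_I$ is the centre of $I$. We have
$$\nabla_e^2\phi(y)=2\phi(y)\big[\exp(-K|e|^2/s^2)\cosh(2Ke\cdot(y-x_I)/s^2)-1\big].$$
Hence $(256s^{-2}-a\cdot\nabla^2)\phi\le C_Ks^{-2}\mathbf 1_I$ for a large fixed $K$. Therefore $\pi_{s/16}(y,I)\ge c$ on $3I$. By (b), $\pi_{s/16}(y,I\setminus E)\le C\delta^{1/d}$. Now (2.1) gives (2.2), and (2.2) gives the doubling property.

Take a cube $I_0\supset B_r(x)$ of side $2^j\le8r$. The bound just proved and (2.1) give $\mu(I_0)\ge c$; for bounded $r$ this is immediate. Suppose $E\subset I_0$ is nonempty and has density below $1-\delta$. Let $E'$ be the union of the parents of the maximal dyadic subcubes in which $E$ has density at least $1-\delta$. Then $|E|\le(1-\delta)|E'|$, and $\mu(E')\le C\mu(E)$ by (2.2). After at most $C\log(|I_0|/|E|)$ repetitions, (2.2) applies to $I_0$. This proves (c).

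(d) Put $\tilde a_e=a_e-\frac\lambda2\operatorname{sgn}\nabla_e^2w$. Let $\tilde w=\min(w+t|x|^2,\frac52tr^2)$ on $B_{3r}$, and $\tilde w=\frac52tr^2$ elsewhere. The minimum is attained by the first entry on $\bar B_r$ and by the second outside $B_{2r}$. Thus
$$\tilde a\cdot\nabla^2\tilde w\le Ct-\tfrac\lambda2|\nabla^2w|\mathbf 1_{B_r}\quad\text{on }\mathbb Z^d.$$
Applying $\pi_r^{\tilde a}$ gives $\pi_r^{\tilde a}(|\nabla^2w|\mathbf 1_{B_r})(0)\le Ct$. Now use (c) for $\tilde a$, with $E=\{|\nabla^2w|>\sqrt t\}\cap B_r$. ∎

The next lemma is a quantitative form of Evans's perturbed test function method [E]. It needs no gradient bound on the corrector $\chi$. Operators act on $\chi$ componentwise.

**Lemma 5.** Let $a,\bar a$ be coefficient fields, and let $\chi:\mathbb Z^d\to\mathbb R^{\mathcal E}$ satisfy $|\chi|\le\delta r^2$. Let $w\in C^3(\mathbb R^d)$ satisfy $|D^2w|+|D^3w|\le1$. There is a lattice function $W$ with $|W-r^2w(\cdot/r)|\le C\delta r^2$ and
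$$a\cdot\nabla^2W\le\bar a\cdot(\partial^2w)(\cdot/r)+C\big(|a+a\cdot\nabla^2\chi-\bar a|+\sqrt\delta+r^{-1}\big).$$
Moreover, $W(x)=0$ if $w$ vanishes within distance $C\sqrt\delta$ of $x/r$.

*Proof.* Let $T_y$ be the second-order Taylor polynomial of $\bar W=r^2w(\cdot/r)$ at $y$. Set
$$W_y(x)=T_y(x)+2|x-y|^3/r+\chi(x)\cdot\partial^2\bar W(y),\qquad W=\min_{y\in\mathbb Z^d}W_y.$$
The first two terms of $W_y(x)$ add up to at least $\bar W(x)+|x-y|^3/r$, with equality when $y=x$. This gives the bound on $W-\bar W$.

A minimizer $y$ satisfies $|x-y|^3/r\le C\delta r|x-y|$, so $|x-y|\le C\sqrt\delta\,r$. This gives the last assertion. Finally,
$$a\cdot\nabla^2W(x)\le a\cdot\nabla^2W_y(x)\le(a+a\cdot\nabla^2\chi)(x)\cdot\partial^2\bar W(y)+C\langle x-y\rangle/r,$$
and $|\partial^2\bar W(y)-\partial^2\bar W(x)|\le C\sqrt\delta$. ∎

Call $a$ **$\delta$-flat on $B_r(z)$** if there are a constant $\bar a\in[\lambda,\Lambda]^{\mathcal E}$ and a function $\chi$ with $|\chi|\le\delta r^2$ such that $|a+a\cdot\nabla^2\chi-\bar a|\le\delta$ on $B_r(z)$. Put
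$$\operatorname{ex}_r(w)=r^{-2}\inf_{l\text{ affine}}\max_{B_r}|w-l|.$$

**Lemma 6.** There is $C_0$ such that for every $\theta\in(0,\frac14)$ there is $\delta>0$ with the following property. If $r\ge1/\delta$ and $a$ is $\delta$-flat on $B_r$, then for every $w$,
$$\operatorname{ex}_{\theta r}(w)\le C_0\operatorname{ex}_r(w)+C\theta^{-2}\max\nolimits_{B_r}|a\cdot\nabla^2w|.$$

*Proof.* Subtract an affine function and the solution of a Dirichlet problem in $B_{r/2}$. We may then assume that $a\cdot\nabla^2w=0$ and $|w|\le r^2$ in $B_{r/2}$.

Consider a sequence of such functions with $\delta\to0$. By the Hölder estimate, along a subsequence, $r^{-2}w(r\cdot)\to\bar w$ locally uniformly and $\bar a$ converges. Suppose $\bar w-T$ has a strict local maximum, where $T$ is quadratic and $\bar a\cdot\partial^2T<0$. Then $w-r^2T(\cdot/r)-\chi\cdot\partial^2T$ is eventually a strict subsolution with an interior maximum, which is impossible. Minima are treated in the same way.

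So $\bar a\cdot\partial^2\bar w=0$ in the viscosity sense. Hence $\bar w$ is within $C\theta^2$ of an affine function on the ball of radius $\theta$. The lemma follows by contradiction. ∎

**Lemma 7.** For each $\eta\in(0,\frac14)$ there is $\delta>0$ such that the following holds for large $\ell$, with $C,c$ independent of $\eta$. If $a$ is $\delta$-flat on $B_r(z)$ for all $r\in[\ell^\eta,\ell^{1-\eta}]$, then:

(i) $|\nabla^2w(z)|\le\ell^{C\eta}\big(s^{-2}\max_{\bar B_s(z)}|w|+\max_{B_s(z)}|a\cdot\nabla^2w|\big)$ for all $w$ and $1\le s\le\ell$;

(ii) $G_\ell(x,z)\le\ell^{C\eta}\langle x-z\rangle^{2-d}\exp(-c|x-z|/\ell)$ for all $x$;

(iii) $\sum_x\pi_\ell(x,z)\ge\ell^{-C\eta}$.

*Proof.* Take $z=0$. For (i), choose $\theta$ with $C_0\le\theta^{-\eta}$ and iterate Lemma 6. The scales below $\ell^\eta$ and above $\ell^{1-\eta}$ each cost a factor $C_\theta\ell^{2\eta}$.

For (ii) and (iii), put $g_r=r^{-d}G_\ell\mathbf 1_{B_r}$. Fix $K$ large, and suppose $\ell^\eta\le r\le Kr\le\ell^{1-\eta}$. Let $\bar a$ come from flatness on $B_{Kr}$. Choose a smooth bump $0\le\phi\le1$ that equals $1$ on $\{|x|\le c\}$, is supported in $\{|x|<\frac12\}$, and is radial in coordinates in which $\bar a\cdot\partial^2$ is the Laplacian. By Newton's theorem, the equation
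$$-\bar a\cdot\partial^2w=\phi-K^{-d}\phi(\cdot/K)$$
has a smooth solution supported in $\{|x|<K/2\}$, with $\|w\|_{C^3}\le C_K$.

Apply Lemma 5 to $\pm w$, and then apply $G_\ell$. With $\phi_r=r^{-d}\phi(\cdot/r)$, we get
$$|G_\ell\phi_r-G_\ell\phi_{Kr}|\le C_Kr^{2-d}\mathbf 1_{B_{Kr}}+C_K\big(\sqrt\delta+r^{-1}+r^2\ell^{-2}\big)g_{Kr}.$$
By doubling, $G_\ell\phi_r$ is comparable to $g_r$, and likewise at scale $Kr$. Thus, for small $\delta$ and large $\ell$,
$$g_r\le C_1g_{Kr}+C_Kr^{2-d}\mathbf 1_{B_{Kr}},\qquad g_r\ge C_1^{-1}g_{Kr}\ \text{ outside }B_{Kr},$$
where $C_1$ does not depend on $K$. Choose $K$ with $C_1\le K^\eta$, and iterate from $r_0=\ell^\eta$ to a radius $r_1$ comparable to $\ell^{1-\eta}$.

For (ii), conclude with $G_\ell(x,0)\le r_0^dg_{r_0}(x)$ and $g_{r_1}(x)\le Cr_1^{-d}\ell^2\exp(-c|x|/\ell)$.

For (iii), take $\ell/2\le|x|\le\ell$. Lemma 4(c) gives $G_\ell(x,0)\ge\ell^{-C\eta}g_{r_0}(x)$ and $g_{r_1}(x)\ge\ell^{2-d-C\eta}$. Sum over these $x$. ∎

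## 3. An initial algebraic rate

We need a lattice analogue of [AS], and give a short direct proof. The use of a Fabes–Stroock lower bound to gain across scales goes back to [CS].

Write $H_r=H_{r,p}$. By comparison, $|H_r|\le C$. By Lemma 4(a),
$$\text{changing the environment outside }B_{kr}(x)\text{ changes }H_r(x)\text{ by at most }C\exp(-ck). \tag{3.1}$$
Subtracting the cell problems at scales $r\le R$ gives, for some random coefficient field $b$,
$$H_R=\tfrac{r^2}{R^2}H_r+\big(1-\tfrac{r^2}{R^2}\big)\pi_R^bH_r. \tag{3.2}$$

We also use the following averaging fact. Let $X$ be a uniformly bounded stationary field, with $X(x)$ within $C/R$ of a function of the environment in $B_{\sqrt R}(x)$. Then
$$[X]_{0,R}^d\le\mathbb E|X(0)|^d+R^{-1/4}\qquad\text{w.o.p. in }R. \tag{3.3}$$
Indeed, apply McDiarmid's inequality to the localized field, grouping sites into cubes of side $\sqrt R$. The squared increments sum to $O(R^{-d/2})$.

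**Proposition 8.** There are $\alpha\in(0,\frac14]$ and a deterministic $\bar F(p)$ such that $\|H_r(0)-\bar F(p)\|_q\le C_qr^{-2\alpha}$ for all $q<\infty$. Moreover,
$$|\mathbb EH_r(0)-\bar F(p)|\le C\|H_r(0)-\mathbb EH_r(0)\|_{2d}. \tag{3.4}$$

*Proof.* Let $I$ be an interval of length $L$. Put $\tau=\|\operatorname{dist}(H_r(0),I)\|_{2d}$ and $S=L+\tau$. Let $R=Nr$. We construct a better interval for $H_R$. Below, $\epsilon_N$ denotes quantities tending to $0$ as $N\to\infty$, uniformly in $r$ and $I$.

Resample the environment outside $B_{kr}$ to obtain $H_r'$. Then $|H_r-H_r'|$ is a subsolution of a linear equation in $B_{kr}$. Lemma 4(a) and the local maximum principle give
$$|H_r(0)-H_r'(0)|\le C\exp(-ck)\big(\operatorname{av}_{B_{kr}}|H_r-H_r'|^d\big)^{1/d}.$$
Hence $\tilde H(x)=\mathbb E[H_r(x)\mid F_y,\ y\in B_{kr}(x)]$ satisfies $\|H_r(x)-\tilde H(x)\|_{2d}\le C\exp(-ck)S$.

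After shifting and possibly reflecting the real line, assume $I=[0,L]$ and $\mathbb P(H_r(0)\ge L/2)\ge\frac12$. Let $\phi_1=\operatorname{dist}(\cdot,I)$, and let $\phi_2$ be the projection onto $I$. Put
$$Z_1=[\phi_1(H_r)]_{0,R},\qquad Z_2=\big(\operatorname{av}_{B_R}\phi_2(H_r)^d\big)^{1/d},\qquad E_i=\big|Z_i-\|\phi_i(H_r(0))\|_d\big|.$$
Then $\|E_i\|_{2d}\le\epsilon_NS$. Indeed, replacing $H_r$ by $\tilde H$ costs $C\exp(-ck)S$. After this replacement, $\operatorname{Var}(Z_i^d)\le C(k/N)^dS^{2d}$. Now use $|s-t|^d\le|s^d-t^d|$ for $s,t\ge0$, and take $k=\sqrt N$.

By Lemma 4(b), $\pi_R^b\phi_1(H_r)(0)\le C_2(\tau+E_1)$. If $Z_2\ge L/8$, then $\phi_2(H_r)\ge L/16$ on a fixed fraction of $B_R$, and Lemma 4(c) applies. Otherwise $E_2\ge L/8$. In both cases,
$$cL-CE_2\le\pi_R^b\phi_2(H_r)(0)\le L.$$
By (3.2), the interval $I'=[cL-C_2\tau,\,L+C_2\tau]$ has parameters
$$L'=(1-c)L+2C_2\tau,\qquad \tau'=\|\operatorname{dist}(H_R(0),I')\|_{2d}\le\epsilon_N(L+\tau).$$
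For a large fixed $N$, the quantity $L+4C_2\tau$ therefore contracts by a fixed factor. Thus $\|H_r(0)-\mathbb EH_r(0)\|_{2d}\le Cr^{-\alpha_0}$ along $r=N^j$, for some $\alpha_0>0$.

For all $R\ge r$, (3.2) and Lemma 4(b) give
$$\|H_R(0)-\mathbb EH_r(0)\|_{2d}\le C\|H_r(0)-\mathbb EH_r(0)\|_{2d}.$$
Consequently $\bar F(p)=\lim_r\mathbb EH_r(0)$ exists, (3.4) holds, and $\|H_r(0)-\bar F(p)\|_{2d}\le Cr^{-\alpha_0}$ for all $r$.

Finally, take $r=R^{1/4}$. By (3.1)–(3.3), $|H_R(0)-\bar F(p)|\le CR^{-\alpha_0/4}+CR^{-1/(4d)}$ w.o.p. in $R$. This gives all moments. ∎

Since $H_{r,p}-H_{r,p'}=\pi_r^b(b\cdot(p-p'))$ for some $b$, the function $\bar F$ is Lipschitz, with ellipticity constants $\lambda,\Lambda$.

## 4. The linearized equations

For a bounded field $p:\mathbb Z^d\to\mathbb R^{\mathcal E}$, let $v_r[p]$ be the bounded solution of
$$r^{-2}v=F_x(p+\nabla^2v)-\bar F(p).$$
Put
$$h_r[p]=r^{-2}v_r[p],\qquad P_r[p]=p+\nabla^2v_r[p],\qquad a_r[p](x)=DF_x(P_r[p](x)).$$
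For constant $p$ we have $h_r[p]=H_{r,p}-\bar F(p)$. Identity (3.2) also holds for $h_r[p]$. Moreover, for some $b$,
$$|h_r[p]-h_r[p']|\le C\pi_r^b|p-p'|. \tag{4.1}$$

**Lemma 9.** Let $p$ be constant. For every $\delta>0$ there is $\epsilon>0$ such that, w.o.p. in $r$, every coefficient field $b$ with $\operatorname{av}_{B_r}|b-a_r[p]|\le\epsilon$ is $\delta$-flat on $B_r$.

*Proof.* **Step 1: a limiting field.** For $s\le s'\le2s$, the function $v_{s'}[p]-v_s[p]$ solves a linear equation with right side $h_{s'}[p]-h_s[p]$. Proposition 8 and Lemma 4(d) give
$$\operatorname{av}_{B_s(y)}|a_{s'}[p]-a_s[p]|\le Cs^{-\alpha\nu}\qquad\text{w.o.p. in }s. \tag{4.2}$$
By stationarity, $a_s[p]$ converges in $L^1(\mathbb P)$, uniformly in $p$, to a stationary field $a_p$. By (4.1), $a_p(0)$ is $L^1$-continuous in $p$. These fields are bounded, so both statements also hold in $L^d(\mathbb P)$.

**Step 2: qualitative homogenization of $a_p$.** Identify stationary fields with random variables. By Lemma 4(b), the operators $\pi_k^{a_p}$ are uniformly bounded on the reflexive space $L^d(\mathbb P)$. By the mean ergodic theorem for resolvents, $\pi_k^{a_p}a_p$ converges in $L^d(\mathbb P)$, as $k\to\infty$, to a bounded field annihilated by $a_p\cdot\nabla^2$. This field is constant in space by the Hölder estimate, and deterministic by ergodicity.

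For any coefficient fields $a,b$, we have $\pi_k^bg-\pi_k^ag=G_k^b[(b-a)\cdot\nabla^2\pi_k^ag]$. Hence
$$|\pi_k^bb-\pi_k^aa|\le Ck^2\pi_k^b|b-a|. \tag{4.3}$$
Fix $\delta'>0$. By continuity and compactness in $p$, there are finitely many pairs $(k,\bar a)$ such that, for every $p$, one of them satisfies $\|\pi_k^{a_p}a_p(0)-\bar a\|_d<\delta'$.

**Step 3: stability.** Let $a=a_s[p]$ with $s=r^{1/4}$. By (3.1) and (4.3), estimate (3.3) applies to $\pi_k^aa-\bar a$. Thus $[\pi_k^aa-\bar a]_{0,r}\le2\delta'$ w.o.p. Summing (4.2) over the scales between $s$ and $r$ also gives $\operatorname{av}_{B_r}|a_r[p]-a|\le\epsilon$ w.o.p.

Flatness on $B_r$ depends only on $b|_{B_r}$, so we may set $b=a$ outside $B_r$. By (2.1), (4.3) and Lemma 4(b),
$$|\pi_r^bb-\bar a|\le Ck^2r^{-2}+C\delta'+Ck^2\epsilon^{1/d}\qquad\text{on }\bar B_r.$$
Choose $\delta'$, and then $\epsilon$, so that the right side is at most $\delta$ for large $r$. The function $\chi=r^2(\pi_r^bb-\bar a)\mathbf 1_{\bar B_r}$ satisfies $b+b\cdot\nabla^2\chi-\bar a=r^{-2}\chi$ on $B_r$. So $b$ is $\delta$-flat there. ∎

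The next proposition is the key step.

**Proposition 10 (rigidity of the Hessian).** For constant $p$ there is a stationary field $P_p$ with
$$\|P_R[p](0)-P_p(0)\|_q\le C_qR^{-2\alpha/3}\qquad(q<\infty). \tag{4.4}$$
For each $\gamma\in(0,\alpha]$, w.o.p. in $R$, every function $w$ with
$$R^{-2}|w|+|F_x(p+\nabla^2w)-\bar F(p)|\le R^{-\gamma}\quad\text{on }\bar B_R(z) \tag{4.5}$$
satisfies $|p+\nabla^2w(z)-P_p(z)|\le R^{-\gamma/2}$.

*Proof.* Take $z=0$. Fix a small $\eta\le\gamma$ and put $t=R^{-\alpha\eta}$. Choose $\theta$ with $9C_0\le\theta^{-\alpha\eta/2}$. Choose $\delta$ small enough for Lemmas 6 and 7, and then $\epsilon$ from Lemma 9. With overwhelming probability, for all $r\in[R^\eta,R]$, the conclusion of Lemma 9 holds and $|h_r[p]|\le t$ on $\bar B_R$. We work on this event.

Let $w$ satisfy (4.5), and let $R^\eta\le r\le R/3$. Let $b$ be the linearization between $p+\nabla^2w$ and $P_r[p]$. Then $|b\cdot\nabla^2(w-v_r[p])|\le2t$ on $B_R$. After subtracting an affine function, Lemma 4(d) gives
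$$\operatorname{av}_{B_r}\big(|p+\nabla^2w-P_r[p]|\wedge1\big)\le C(\operatorname{ex}_{3r}(w)+t)^\nu. \tag{4.6}$$
If $\operatorname{ex}_{3r}(w)$ is below a fixed threshold, it follows that $b$ is $\delta$-flat on $B_r$. Lemma 6, applied to $w-v_r[p]$, then gives
$$\operatorname{ex}_{\theta r}(w)\le9C_0\operatorname{ex}_{3r}(w)+C_\theta t .$$
Iterate this, starting from $\operatorname{ex}_R(w)\le t$. The accumulated factor is at most $C_\theta R^{\alpha\eta/2}$. So for large $R$ the threshold is never reached, and
$$\operatorname{ex}_{3r}(w)\le C_\theta R^{-\alpha\eta/2}\qquad\text{for all }r\in[R^\eta,R/3].$$

Now let $w$ and $w'$ both satisfy (4.5). By (4.6) and Lemma 9, the linearization between $p+\nabla^2w$ and $p+\nabla^2w'$ is $\delta$-flat on all these balls $B_r$. Lemma 7(i) gives, for small $\eta$,
$$|\nabla^2(w-w')(0)|\le4R^{C\eta-\gamma}\le R^{-2\gamma/3}.$$

For $R'\in[R,2R]$, the function $v_{R'}[p]$ satisfies (4.5) with $\gamma=\alpha$ w.o.p. Also $|P_{R'}[p]|\le CR^2$ always. Summing over dyadic scales gives (4.4). Taking $w'=v_R[p]$ proves the second assertion. ∎

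Combine (4.4) with (4.1) and (3.1), taking $R=|p-p'|^{-1/3}$ and $R=\langle x-z\rangle^{1/2}$ respectively. We obtain
$$\|P_p(x)\|_q\le C_q,\quad \|P_p(x)-P_{p'}(x)\|_q\le C_q|p-p'|^\sigma,\quad \|\Delta_zP_p(x)\|_q\le C_q\langle x-z\rangle^{-\sigma}. \tag{4.7}$$

Call a deterministic field $p$ *slow* if it is bounded by $C$ and is $C/\ell$-Lipschitz. For such $p$, put $P^*(x)=P_{p(x)}(x)$. Call a random coefficient field $b$ *regular* (for $p$) if, uniformly in $z$ and $1\le r\le\ell$,
$$\operatorname{av}_{x\in B_r(z)}|b(x)-DF_x(P^*(x))|\prec r^{-\sigma}.$$

**Corollary 11.** Let $p$ be slow.

(a) $P_\ell[p](x)-P^*(x)\prec\ell^{-\sigma}$. The field $a_\ell[p]$ is regular, and so is the linearization between $P_\ell[p]$ and $P_\ell[p]^z$, uniformly in $z$.

(b) If $b$ is regular, then for every $\eta$ and $z$ the conclusions of Lemma 7 hold w.o.p. In particular,
$$G_\ell^b(x,z)+\langle x-z\rangle^2|\nabla_x^2G_\ell^b(x,z)|\prec\langle x-z\rangle^{2-d}\exp(-c|x-z|/\ell). \tag{4.8}$$

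*Proof.* (a) By (4.1) and Lemma 4(a), $|h_r[p](x)-h_r[p(x)](x)|\le Cr/\ell$. Take $r=\sqrt\ell$. Proposition 8, (3.2) and Lemma 4(b) give $h_\ell[p]\prec\ell^{-\alpha}$. Hence, w.o.p., $v_\ell[p]$ satisfies (4.5) around $x$, for the constant vector $p(x)$, with $R=\ell^{1-\alpha/3}$ and $\gamma=\alpha/4$. This proves the first claim. By (4.7), it follows that $P_\ell[p]^z(x)-P^*(x)\prec\ell^{-\sigma}+\langle x-z\rangle^{-\sigma}$, which gives regularity.

(b) By (4.4) and (4.7), $\operatorname{av}_{B_r(z)}|b-a_r[p(z)]|\prec r^{-\sigma}+(r/\ell)^\sigma$. So Lemma 9 applies w.o.p. at all $r\in[\ell^\eta,\ell^{1-\eta}]$. For the second derivative in (4.8), apply Lemma 7(i) at $x$ with $s=\min(|x-z|/2,\ell)$. For bounded $|x-z|$, use (ii) directly. ∎

## 5. Proofs of Theorems 1 and 2

### 5.1 The random error

Let $p$ be slow. Subtracting the equations for $v_\ell[p]^z$ and $v_\ell[p]$ gives
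$$\Delta_zv_\ell[p]=c_zG_\ell^b(\cdot,z),\qquad c_z=(F_z'-F_z)(P_\ell[p]^z(z)). \tag{5.1}$$
By Corollary 11, $b$ is regular and $c_z\prec1$. By (1.2) and (4.8),
$$h_\ell[p](x)-\mathbb Eh_\ell[p](x)\prec\ell^{-2}\Big(\sum_z\langle z\rangle^{4-2d}\exp(-c|z|/\ell)\Big)^{1/2}\prec\ell^{-\beta}. \tag{5.2}$$
Together with (3.4), this proves Theorem 1 for $k=0$.

### 5.2 Derivatives

We use two observations.

**(L)** If $b$ is regular and $g(x)\prec\langle x/\ell\rangle^k$ uniformly in $x$, then $w=G_\ell^bg$ satisfies $\ell^{-2}|w(x)|+|\nabla^2w(x)|\prec\langle x/\ell\rangle^k$.

This follows from Lemma 4(b) and Lemma 7(i).

**(I)** Suppose $X$ depends smoothly on a parameter in a fixed ball or product of balls. If $X\prec\ell^{-\gamma}$ and all its derivatives are $\prec1$, uniformly in the parameter, then all its derivatives are $\prec\ell^{-\gamma}$.

To see this, apply $\|\phi\|_{C^k}\le C\|\phi\|_\infty^{1-k/n}\|\phi\|_{C^n}^{k/n}$, with $n$ large, to $\phi=\mathbb E[ZX]$, where $Z$ is in the unit ball of the dual of $L^q$.

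Differentiate the cell problem at scale $\ell$ with respect to $p$. This is justified by difference quotients and Lemma 4(a). A derivative $w$ of order $k$ solves
$$(\ell^{-2}-a_\ell[p]\cdot\nabla^2)w=g,$$
where $g$ is a polynomial, with bounded coefficients, in the lattice Hessians of lower-order derivatives. By (L) and induction, $D_p^kH_{\ell,p}(0)\prec1$ for all $k$. By (I), all $p$-derivatives of $H_{2\ell,p}(0)-H_{\ell,p}(0)$ are $\prec\ell^{-\beta}$. Summing over dyadic scales shows that $\bar F$ is smooth and proves Theorem 1. ∎

### 5.3 The systematic error

Fix a smooth $\mathsf p:\mathbb R^d\to\mathbb R^{\mathcal E}$ that is bounded together with all its derivatives. Consider the slow fields
$$p(x)=\mathsf p(y+\tau x/\ell)+p',\qquad y\in\mathbb R^d,\quad|\tau|\le1,\quad|p'|\le1. \tag{5.3}$$
Such a field is also of this form at each scale $r\le\ell$, with $\tau$ replaced by $\tau r/\ell$.

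**Proposition 12.** Uniformly over (5.3) and over $x$, we have $h_\ell[p](x)\prec\ell^{-\beta}$. For $1\le r\le\ell$,
$$\mathbb Eh_r[p](x)-\mathbb Eh_r[p(x)](0)\prec(r/\ell)^2r^{-\beta}. \tag{5.4}$$
The function $\chi=D_{p'}v_\ell[p]$ satisfies $\ell^{-2}\chi\prec\ell^{-\beta}$ and $\nabla^2\chi\prec1$. With $a=a_\ell[p]$,
$$a+a\cdot\nabla^2\chi-D\bar F(p)=\ell^{-2}\chi. \tag{5.5}$$

*Proof.* By translation it suffices to take $x=0$. We now know that $\bar F$ is smooth, and $|\partial_\tau^kp(x)|\le C\langle x/\ell\rangle^k$. The induction above therefore shows that all $(\tau,p')$-derivatives of $h_\ell[p](0)$ and $P_\ell[p](0)$ are $\prec1$.

Suppose that $h_\ell[p]\prec\ell^{-\gamma}$ uniformly over (5.3), for some $\gamma\in[0,\beta]$. This is true for $\gamma=0$. Put
$$m_r(\tau)=\mathbb E\,h_r[\mathsf p(y+\tau\cdot/r)+p'](0).$$
By (I), $m_r''\prec r^{-\gamma}$. The reflection $x\mapsto-x$ preserves both $\nabla^2$ and the law of the environment, so $m_r$ is even. Therefore
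$$m_r(\tau r/\ell)-m_r(0)\prec(r/\ell)^2r^{-\gamma}. \tag{5.6}$$
Theorem 1 gives $m_r(0)\prec r^{-\beta}$. With (5.2), we obtain
$$h_r[p]\prec r^{-\beta}+\ell^{-2}r^{2-\gamma}.$$
By (3.2) and Lemma 4(b), the same bound holds for $h_\ell[p]$. Choosing $r=\ell^{2/(2+\beta-\gamma)}$ improves $\gamma$ to
$$\gamma'=\frac{2\beta}{2+\beta-\gamma}=\gamma+\frac{(2-\gamma)(\beta-\gamma)}{2+\beta-\gamma}\le\beta .$$
The iterates increase to $\beta$, so $h_\ell[p]\prec\ell^{-\beta}$. Now (5.6) gives (5.4), and (I) gives the bound on $\chi$. Differentiating the equation gives (5.5). ∎

From now on, let $p(x)=\partial^2\bar u(x/\ell)$ and $w=U-\bar U$. Since $\nabla^2\bar U=p+O(\ell^{-2})$, the linearization $b$ between $\nabla^2U$ and $P_r[p]$ satisfies
$$-b\cdot\nabla^2(w-v_r[p])=h_r[p]+O(\ell^{-2})\qquad\text{in }D_\ell. \tag{5.7}$$
Take $r=\ell$. ABP and Proposition 12 give $\max|w|\prec\ell^{2-\beta}$. This proves Theorem 2. ∎

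## 6. The response to one site

Let $G_D^b$ be the Dirichlet Green function of $-b\cdot\nabla^2$ in $D_\ell$. Let $\varrho$ be the signed distance to $\partial(\ell D)$, positive inside. Linearizations involving $U$ are redefined to equal $DF_x(P^*(x))$ outside $D_\ell$.

All arguments of this section also apply, uniformly for bounded $p_0$ and with $p\equiv p_0$, to the *model problem*
$$F_x(p_0+\nabla^2w)=\bar F(p_0)\ \text{ in }B_\ell,\qquad w=0\ \text{ outside }B_\ell.$$

**Lemma 13.** For $x\in D_\ell$, $\nabla^2U(x)-P^*(x)\prec\langle\varrho(x)\rangle^{-\sigma}$. Consequently the linearization between $\nabla^2U$ and $\nabla^2U^z$ is regular. So is the linearization between $\nabla^2U$ and $P_r[p]$, uniformly for $\sqrt\ell\le r\le\ell$.

*Proof.* Let $M(s)=\max_{\varrho\le s}|w|$. For $C\le s\le c\ell$, the function
$$\psi=1-\exp\big(-(\varrho+\max\nolimits_{\mathcal E}|e|)/s\big)$$
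satisfies $b\cdot\nabla^2\psi\le-cs^{-2}$ on $\{0<\varrho<s\}$, for every coefficient field $b$. This follows from $|D\varrho|=1$ and $|D^k\varrho|\le C\ell^{1-k}$.

Use $\psi$ as a barrier in (5.7) with $r=s$. Since $\beta\ge1$, we have $v_s[p]\prec s$. Thus, for $\theta\in(0,1)$ and $C/\theta\le s\le c\ell$,
$$M(\theta s)\le C\theta M(2s)+Zs,\qquad Z\prec1,$$
with $C$ independent of $\theta$. Start from $\max|w|\prec\ell$ and iterate. The loss in $M(s)/s$ is at most $\ell^{C/\log(1/\theta)}$. Since $\theta$ is arbitrary, $M(s)\prec s$ for $s\ge1$.

If $\varrho(x)\ge\ell^\eta$, take $R=\varrho(x)^{2/3}$. Around $x$, with the constant vector $p(x)$, the left side of (4.5) is then $\prec R^{-1/2}$, so Proposition 10 applies. If $\varrho(x)<\ell^\eta$, then $\nabla^2w(x)\prec\ell^\eta$. Since $\eta$ is arbitrary, the first claim follows. Regularity follows from it, (4.7) and Corollary 11(a). ∎

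**Lemma 14.** Let $b$ be regular for $p$. Then $G_D^b(x,z)\prec\langle x-z\rangle^{2-d}$. Moreover, there are $\sigma_0>0$ and a random variable $Z\prec\ell^{-\sigma_0}$ such that, simultaneously for all $g\in C^\vartheta(\bar D)$,
$$\max_{x\in D_\ell}\big|\ell^{-2}G_D^b[g(\cdot/\ell)](x)-(\bar Gg)(x/\ell)\big|\le Z\|g\|_{C^\vartheta}.$$

*Proof.* By comparison, $G_D^b\le G_\ell^b+G_D^b\pi_\ell^b$. Iterate this $d$ times and use (4.8). Each term $G_\ell^b(\pi_\ell^b)^j$ satisfies the claimed bound. For the remainder, use $(\pi_\ell^b)^d(y,z)\prec\ell^{-d}$ and $\sum_yG_D^b(x,y)\le C\ell^2$.

For the second claim, take $\chi$ from Proposition 12, and set it to zero outside $\bar D_\ell$. By (5.5) and regularity,
$$\big(\operatorname{av}_{D_\ell}|b+b\cdot\nabla^2\chi-D\bar F(p)|^d\big)^{1/d}\prec\ell^{-\sigma}.$$
Let $\|g\|_{C^\vartheta}=1$. Extend $g$, and mollify it at scale $t$ to get $g_t$. By Schauder theory, $\bar Gg_t$ has an extension with $C^3$ norm at most $Ct^{-2}$.

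Apply Lemma 5 to $\pm\bar Gg_t$, with $\bar a=D\bar F(p)$ and $\delta=\ell^{-2}\max|\chi|$, and then apply ABP. The error is at most $Ct^\vartheta+t^{-2}Z'$, where $Z'\prec\ell^{-\sigma}$ does not depend on $g$. Take $t=\ell^{-\sigma/3}$. ∎

The exponent $\sigma_0$ can be chosen the same for all fields in Lemma 13. Fix $\kappa>0$ small compared with $\sigma_0$, and let
$$\ell^{1-\kappa}\le r\le2\ell^{1-\kappa}. \tag{6.1}$$
We use the classical bounds $\bar G(x,y)\le C|x-y|^{2-d}\log(2+|x-y|^{-1})$ and $|D_x\bar G|+|D_y\bar G|\le C|x-y|^{1-d}$.

For constant $p_0$, define the total response of the cell problem to resampling the site $z$:
$$\zeta_{r,p_0}(z)=\sum_x\Delta_zh_r[p_0](x).$$

**Proposition 15.** There is a field $\zeta_{p_0}$, continuous in $p_0$ in every $L^q$, with $\|\zeta_{r,p_0}(z)-\zeta_{p_0}(z)\|_q\le C_qr^{-\sigma}$. There is $\kappa'>0$ such that, for $x,z\in D_\ell$ with $\varrho(z)\ge\ell^{1-\kappa'}$ and $|x-z|\ge\ell^{1-\kappa'}$,
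$$\ell^{d-2}\Delta_zU(x)-\bar G(x/\ell,z/\ell)\,\zeta_{p(z)}(z)\prec\ell^{-\sigma}. \tag{6.2}$$
For all $x,z\in D_\ell$, $\Delta_zU(x)\prec\langle x-z\rangle^{2-d}$.

*Proof.* Put $Y=\Delta_zU$ and $\tilde Y=\Delta_zv_r[p(z)]$. As in (5.1),
$$-b\cdot\nabla^2Y=c_z\mathbf 1_z\ \text{ in }D_\ell,\qquad (r^{-2}-\tilde b\cdot\nabla^2)\tilde Y=\tilde c_z\mathbf 1_z\ \text{ in }\mathbb Z^d,$$
with $c_z,\tilde c_z\prec1$. Lemmas 13 and 14 give the last assertion. Subtracting the equations gives
$$-b\cdot\nabla^2(Y-\tilde Y)=r^{-2}\tilde Y+(c_z-\tilde c_z)\mathbf 1_z+(b-\tilde b)\cdot\nabla^2\tilde Y. \tag{6.3}$$

Let $B=B_{\ell^{1-\kappa/2}}(z)$, and take $\kappa'<\kappa/2$. By (3.1), outside the concentric ball of half the radius, $\tilde Y$ and $\nabla^2\tilde Y$ are smaller than every power of $\ell^{-1}$. In particular, $\tilde Y$ is negligible at $x$ and outside $D_\ell$.

On $B$, Lemma 13, (4.4) and (4.7) give $\nabla^2U-P_r[p(z)]\prec\ell^{-\sigma_1}$, where $\sigma_1>0$ does not depend on $\kappa'$. The same bound holds after resampling $z$. Hence $c_z-\tilde c_z\prec\ell^{-\sigma_1}$, and $b-\tilde b\prec\ell^{-\sigma_1}$ on $B$. By (4.8), $\sum|\nabla^2\tilde Y|\prec1$. So the last two terms in (6.3) have total absolute mass $\prec\ell^{-\sigma_1}$.

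Let $s=\ell^{1-2\kappa}$. Let $g$ be $r^{-2}\tilde Y$ multiplied by a standard smooth cutoff supported in $B\setminus B_s(z)$. By (4.8),
$$\sum|g|\prec1,\qquad \sum|r^{-2}\tilde Y-g|\prec\ell^{-2\kappa}.$$
By (4.8) and the Hölder estimate at scale $s$, we have $\|\ell^dg(\ell\,\cdot)\|_{C^\vartheta}\prec\ell^{C\kappa}$.

Apply the second part of Lemma 14 to $g$, and the first part to all remaining sources in (6.3). Then replace $\bar G(x/\ell,\cdot)$ on $B/\ell$ by its value at $z/\ell$. This gives
$$\ell^{d-2}Y(x)-\bar G(x/\ell,z/\ell)\,\zeta_{r,p(z)}(z)\prec\ell^{C\kappa-\sigma_0}+\ell^{d\kappa'}\big(\ell^{-\sigma_1}+\ell^{-\kappa/2}\big). \tag{6.4}$$
For small $\kappa'$, the right side is $O(\ell^{-\sigma})$.

Apply (6.4) to the model problem, with $z=0$ and $|x|$ close to $\ell/2$. There $\bar G(x/\ell,0)\ge c$, and $Y$ does not depend on $r$. Hence $\zeta_{r',p_0}-\zeta_{r,p_0}\prec r^{-\sigma}$ for $r\le r'\le2r$. Summing over dyadic scales gives the limit $\zeta_{p_0}$ and the rate. Each $\zeta_{r,p_0}$ is continuous in $p_0$ by (4.1) and (3.1), so the limit is too. Finally, (6.4) gives (6.2) after decreasing $\kappa'$. ∎

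**Lemma 16.** If $d\in\{2,3\}$, then $\max_{D_\ell}\ell^{-2}|\mathbb Ew|\le C\ell^{-d/2-\sigma}$.

*Proof.* Here $\beta=d/2$ and $2-\beta\ge\frac12$. Take $r$ as in (6.1), and let $s=\ell^{1-5\kappa}$. Omit $[p]$ from the notation. By Proposition 12,
$$\ell^{-2}v_r\prec\ell^{-\beta-\kappa/2},\qquad r^{-2}v_s\prec\ell^{-\beta-\kappa/2}.$$
The function $v_r-v_s$ solves a linear equation with right side $h_r-h_s\prec s^{-\beta}$. By the Hölder estimate, $r^{-2}(v_r-v_s)(\ell\,\cdot)$ has $C^\vartheta(\bar D)$ norm $\prec\ell^{-\beta+C\kappa}$.

Insert $h_r=r^{-2}(v_r-v_s)+r^{-2}v_s$ into (5.7). Apply Lemma 14 to the first term and ABP to the rest. We get
$$\ell^{-2}w(x)-\bar G[h_r(\ell\,\cdot)](x/\ell)\prec\ell^{-\beta-\kappa/2}. \tag{6.5}$$

For the model problem, $\mathbb Eh_r[p_0]$ is constant in space and $w$ does not depend on $r$. Taking expectations in (6.5) at $x=0$ therefore gives
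$$\mathbb Eh_{r'}[p_0]-\mathbb Eh_r[p_0]\prec\ell^{-\beta-\kappa/2}$$
for $r,r'$ in the range (6.1). These means tend to zero as $r\to\infty$. Summing over dyadic scales gives $\mathbb Eh_r[p_0]\prec\ell^{-\beta-\kappa/2}$.

By (5.4), the same bound holds for $\mathbb Eh_r[p]$. Now take expectations in (6.5) for the original problem. ∎

## 7. Proof of Theorem 3

### 7.1 The noise

Order $\mathbb Z^d$ lexicographically, and let $\mathcal F_z$ be generated by $(F_y)_{y\le z}$. Define
$$\xi_{p_0}(z)=-\mathbb E[\zeta_{p_0}(z)\mid\mathcal F_z],\qquad Q(p_0)=\mathbb E\,\xi_{p_0}(0)^2 .$$
The field $\xi_{p_0}$ is stationary, and $Q$ is continuous. Exchanging $F_z$ and $F_z'$ changes the sign of $\zeta_{p_0}(z)$. So the $\xi_{p(z)}(z)$ are martingale differences.

For $\psi\in L^2(D)$, extended by zero, let $\psi_\ell(z)$ be its mean on the cell $(z+[0,1)^d)/\ell$. Put
$$M_\ell(\psi)=\ell^{-d/2}\sum_{z\in D_\ell}\psi_\ell(z)\,\xi_{p(z)}(z).$$
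Burkholder's inequality gives
$$\|M_\ell(\psi)\|_q\le C_q\|\psi\|_{L^2(D)}. \tag{7.1}$$

Let $\psi$ be continuous. The sum of the squares of the summands converges in $L^1$ to $\int_D\psi^2Q(\partial^2\bar u)$. To see this, freeze $\psi$ and $p$ on small macroscopic cubes, and use the ergodic theorem and the $L^2$-continuity of $\xi_{p_0}$ in $p_0$. The largest summand tends to zero in $L^2$, because fourth moments are bounded. The martingale central limit theorem [HH, Theorem 3.2] gives
$$M_\ell(\psi)\Longrightarrow\int_D\psi\sqrt{Q(\partial^2\bar u)}\,d\mathcal W. \tag{7.2}$$
By (7.1), this extends to all $\psi\in L^2(D)$. By linearity, the convergence is joint in finitely many $\psi$.

Every bounded function $X$ of $(F_z)_{z\in D_\ell}$ has the martingale decomposition
$$X-\mathbb EX=-\sum_{z\in D_\ell}\mathbb E[\Delta_zX\mid\mathcal F_z]. \tag{7.3}$$

### 7.2 Part (a)

Take $X=\ell^{-2-d/2}\sum_{x\in D_\ell}\varphi(x/\ell)U(x)$ and $\psi(y)=\int_D\varphi(x)\bar G(x,y)\,dx$. Sum the estimates of Proposition 15 over $x$. This gives
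$$\ell^{d/2}\Delta_zX-\psi_\ell(z)\zeta_{p(z)}(z)\prec\begin{cases}\ell^{-\sigma}&\text{if }\varrho(z)\ge\ell^{1-\kappa'},\\ 1&\text{otherwise.}\end{cases}$$
The second case concerns $O(\ell^{d-\kappa'})$ sites. By (7.3) and Burkholder's inequality, $X-\mathbb EX-M_\ell(\psi)\prec\ell^{-\sigma}$. Now (7.2) proves (a).

### 7.3 Part (b)

Let $d\le3$. Put $\mathcal U_\ell(y)=M_\ell(\bar G(y,\cdot))$ for $y\in D$, and $\mathcal U_\ell=0$ elsewhere.

For fixed $x$, estimate (6.2) excludes only $O(\ell^{d-\kappa'})$ sites $z$. By rearrangement, the sum of $\ell^{d-4}\langle x-z\rangle^{4-2d}$ over those sites is $O(\ell^{-\kappa'(4-d)/d})$. So (7.3), Burkholder's inequality and Lemma 16 give
$$\max_{x\in D_\ell}\big|\ell^{d/2}(u_\ell-\bar u)(x/\ell)-\mathcal U_\ell(x/\ell)\big|\prec\ell^{-\sigma}.$$

The operator $\bar G$ maps $L^2(D)$ into $H^2(D)\subset C^{1/2}(\bar D)$. By duality and (7.1),
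$$\|\mathcal U_\ell(y)-\mathcal U_\ell(y')\|_q\le C_q|y-y'|^{1/2}.$$
Kolmogorov's criterion bounds all moments of $\|\mathcal U_\ell\|_{C^{1/4}}$, uniformly in $\ell$. This gives tightness and the moment bound in (b). Convergence of finite-dimensional distributions is (7.2).

### 7.4 Nondegeneracy

If $F_0(p_0)$ is almost surely constant, then $v_r[p_0]=0$, so $Q(p_0)=0$.

Conversely, suppose $Q(p_0)=0$. Write $h_r=h_r[p_0]$, and let $\mathbb E_0$ integrate out $F_0$. By Proposition 15, the limit
$$\Gamma=\lim_{r\to\infty}\sum_x\big(h_r(x)-\mathbb E_0h_r(x)\big)$$
exists in $L^2$. It satisfies $\zeta_{p_0}(0)=\Delta_0\Gamma$ and $\xi_{p_0}(0)=\mathbb E[\Gamma\mid\mathcal F_0]$.

Consider the orthogonal Hoeffding decomposition $\Gamma=\sum_S\Gamma_S$ over finite sets $S\subset\mathbb Z^d$. We have $\Gamma_S=0$ unless $0\in S$. If $0\in S$, then $\Gamma_S=\lim_r\sum_x(h_r(x))_S$, and the norm of this expression is invariant under translations of $S$. Also
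$$Q(p_0)=\sum_{\max S=0}\|\Gamma_S\|_2^2.$$
Every nonempty finite set has a translate with maximum $0$. Hence $\Gamma=0$, so $\zeta_{p_0}=0$ and $\zeta_{r,p_0}\prec r^{-\sigma}$.

By (5.1), $\zeta_{r,p_0}(z)=c_z\sum_x\pi_r^b(x,z)$. Lemma 7(iii) gives $c_z\prec r^{-\sigma}$, and then (4.8) gives
$$\Delta_zP_r[p_0](0)\prec r^{-\sigma}\langle z\rangle^{-d}.$$
By stationarity, $\mathbb EP_r[p_0](0)=p_0$. So (1.2) shows that $P_r[p_0](0)\to p_0$ in $L^2$. Passing to the limit in the cell problem gives $F_0(p_0)=\bar F(p_0)$ almost surely.

### 7.5 Part (c)

Choose $y\in D$ such that $F_0(\partial^2\bar u(y))$ is not almost surely constant. By continuity, there is $c>0$ such that, for large $\ell$ and all $x/\ell$ near $y$, the independent events
$$\{|F_x(\nabla^2\bar U(x))-f(x/\ell)|\ge c\}$$
have probability at least $c$. With probability tending to one, some such event occurs. At that site, (1.1) forces $|\nabla^2w(x)|\ge c'$. Hence $\max|w|\ge c''$, which proves (c). ∎

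## References

[AFK] S. Armstrong, S. Ferguson, T. Kuusi, *Homogenization, linearization and large-scale regularity for nonlinear elliptic equations*, arXiv:1805.00467; *Higher-order linearization and regularity in nonlinear homogenization*, arXiv:1910.03987.

[AFL] S. Armstrong, B. Fehrman, J. Lin, *Green function and invariant measure estimates for nondivergence form elliptic homogenization*, arXiv:2211.13279.

[AL] S. Armstrong, J. Lin, *Optimal quantitative estimates in stochastic homogenization for elliptic equations in nondivergence form*, Arch. Ration. Mech. Anal. 225 (2017).

[AS] S. Armstrong, C. Smart, *Quantitative stochastic homogenization of elliptic equations in nondivergence form*, Arch. Ration. Mech. Anal. 214 (2014); corrected version arXiv:1306.5340v5.

[AvL] M. Avellaneda, F.-H. Lin, *Compactness methods in the theory of homogenization II*, Comm. Pure Appl. Math. 42 (1989).

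[BSW] M. Biskup, M. Salvi, T. Wolff, *A central limit theorem for the effective conductance: linear boundary data and small ellipticity contrasts*, Comm. Math. Phys. 328 (2014).

[CS] L. Caffarelli, P. Souganidis, *Rates of convergence for the homogenization of fully nonlinear uniformly elliptic pde in random media*, Invent. Math. 180 (2010).

[CSW] L. Caffarelli, P. Souganidis, L. Wang, *Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media*, Comm. Pure Appl. Math. 58 (2005).

[DGO] M. Duerinckx, A. Gloria, F. Otto, *The structure of fluctuations in stochastic homogenization*, Comm. Math. Phys. 377 (2020).

[E] L. C. Evans, *The perturbed test function method for viscosity solutions of nonlinear PDE*, Proc. Roy. Soc. Edinburgh A 111 (1989).

[FN] J. Fischer, S. Neukamm, *Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems*, Arch. Ration. Mech. Anal. 242 (2021).

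[FS] E. Fabes, D. Stroock, *The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations*, Duke Math. J. 51 (1984).

[GiT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.

[GM] Y. Gu, J.-C. Mourrat, *Scaling limit of fluctuations in stochastic homogenization*, arXiv:1503.00578.

[GPT] X. Guo, J. Peterson, H. V. Tran, *Quantitative homogenization in a balanced random environment*, arXiv:1903.12151.

[GST] X. Guo, T. Sprekeler, H. V. Tran, *Homogenization of non-divergence form operators in i.i.d. random environments*, arXiv:2512.04410.

[GT1] X. Guo, H. V. Tran, *Stochastic integrability of heat-kernel bounds for random walks in a balanced random environment*, arXiv:2209.14293.

[GT2] X. Guo, H. V. Tran, *Optimal convergence rates in stochastic homogenization in a balanced random environment*, arXiv:2301.01267.

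[HH] P. Hall, C. Heyde, *Martingale Limit Theory and Its Application*, Academic Press, 1980.

[HM] J. Huang, Y. Ma, *Quantitative homogenization and large-scale regularity for nondivergence-form equations under a critical ellipticity moment*, arXiv:2609.38849.

[KT] H.-J. Kuo, N. Trudinger, *Linear elliptic difference inequalities with random coefficients*, Math. Comp. 55 (1990), 37–53.

[La] G. Lawler, *Weak convergence of a random walk in a random environment*, Comm. Math. Phys. 87 (1982).

[Li] F.-H. Lin, *Second derivative $L^p$-estimates for elliptic equations of nondivergent type*, Proc. Amer. Math. Soc. 96 (1986).

[S] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).
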